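\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{claim}[defn]{Claim}
\newtheorem{obs}[defn]{Observation}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{concl}[defn]{Conclusion}
\newtheorem{conv}[defn]{Convention}
\newtheorem{qst}[defn]{Question}
\newtheorem{disc}[defn]{Discussion}
\newtheorem*{thm-m}{Main Theorem}
\newtheorem*{thm-x}{Theorem}
\newtheorem{thm-lit}{Theorem}
\renewcommand{\thethm}{}
\makeatletter
\expandafter\renewcommand\csname thethm-lit\endcsname{\Alph{thm-lit}}
\makeatother

\newcommand{\tlf}{\trianglelefteq}
\newcommand{\de}{\mathcal{D}}
\newcommand{\ba}{\mathfrak{B}}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\mb}{\mathbf{b}}
\newcommand{\mc}{\mathbf{c}}
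\newcommand{\me}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\vp}{\varphi}
\newcommand{\rstr}{\upharpoonright}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Sep}{\operatorname{Sep}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Face}{\operatorname{Face}}

\title[Continuum many classes above every low theory]{Keisler's order has continuum many classes above every low theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show in ZFC that every $F_\sigma$ quasi-order on a compact metrizable space embeds into
Keisler's order on the low theories, strictly above any prescribed low theory. In particular,
above each low theory there are infinite descending chains and a copy of
$\mcp(\omega)/\mathrm{fin}$, and there is no maximal low theory. The proof attaches a rate of
growth to an arbitrary low theory and builds ultrafilters which detect such rates exactly.
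We also determine Keisler's order on the generic clique-free hypergraphs: the class of
$T_{n,k}$ depends only on the arity, and these classes form a descending chain.
\end{abstract}

\maketitle

Keisler's order \cite{keisler} compares complete countable theories by the difficulty of
saturating their ultrapowers. One writes $T_0 \tlf T_1$ if, for every infinite $\lambda$, each
regular ultrafilter on $\lambda$ which gives $\lambda^+$-saturated ultrapowers of models of $T_1$
does the same for $T_0$. The order is now known to be large, and it is natural to ask how widely
its complexity is spread.

\begin{qst}
Which theories have infinitely many classes above them? Is there a maximal low theory?
\end{qst}

The stable theories form two classes \cite[Chapter VI]{Sh:c}. Malliaris and Shelah
\cite{infinite} found the first infinite chain, a descending one, made of disjoint unions of
generic clique-free hypergraphs. Ulrich \cite{U-amalg} separated hypergraphs of adjacent arities,
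and proved in \cite{U-low} that the low theories form an initial segment of the order and that
there is a least non-low class. The strongest result on the size of the order is the embedding of
$\mcp(\omega)/\mathrm{fin}$ in \cite{notsimple}; the Turing degrees also embed \cite{turing}.
The theories $T_{\mathfrak m}$ of \cite{notsimple} are filtered random graphs, and they were shown in
\cite{boolean} to be incomparable with the hypergraphs. These results concern particular families
of rank one theories. Here the starting point is an arbitrary low theory, with no restriction on
its forking or its amalgamation properties.

\begin{thm-m}[see Theorem \ref{t:main}; in ZFC]
Let $T$ be a low theory and let $\leq$ be an $F_\sigma$ quasi-order on a compact metrizable
space $X$. There is a Borel assignment $x \mapsto T_x$ of low theories, each strictly above $T$,
such that
\[ T_x \tlf T_y \iff x \leq y . \]
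Hence no low theory is maximal among the low theories, and above each of them Keisler's order has
an infinite descending chain and an antichain of size continuum.
\end{thm-m}

Taking for $T$ the random graph and for $\leq$ inclusion modulo finite sets, one recovers the
embedding of \cite{notsimple}, and with it the existence of an infinite descending chain
\cite{infinite}. The theorem goes further in both $T$ and $\leq$. For instance, it covers
$\mcp(\omega)/I$ for every $F_\sigma$ ideal $I$. If $T \tlf T'$ and $T'$ is not low, the whole copy
lies strictly between $T$ and $T'$.

The theories $T_x$ are obtained by adjoining to $T$ a rank one theory $S_f$, where $f$ is a
rapidly growing function. This family characterizes lowness: \emph{a theory is non-low if and only
if it lies above every $S_f$} (Theorem \ref{t:low}). We prove nothing about the order among the
non-low theories.

Our second result concerns the theories behind the original chain. We index them as in
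\cite{infinite}.

\begin{defn}
For $n > k \geq 2$, let $T_{n,k}$ be the model completion of the theory of $(k+1)$-uniform
hypergraphs, with edge relation $R$, which have no clique on $n+1$ vertices.
\end{defn}

These theories eliminate quantifiers, and are simple and unstable \cite{hrushovski}.

\begin{thm-x}[Theorem \ref{t:hyper}]
$T_{n,k} \tlf T_{n',k'}$ if and only if $k \geq k'$.
\end{thm-x}

The new part is the existence of the reductions: the size of the forbidden clique is irrelevant,
and the hypergraphs themselves form a chain, without passing to unions. That the chain is strict is
then a consequence of \cite{U-amalg}.

\begin{disc} \emph{(The method and its sources.)}
\emph{In a low theory, among sufficiently many instances of a formula, all non-forking for the
same first-order reason, some $q$ have a non-forking conjunction. ``Sufficiently many'' is a
function of $q$, and a countable theory gives only countably many such functions. We show that
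these bounds survive, up to composition, through the whole construction of an ultrafilter, and
that they prevent saturation of $S_f$ when $f$ grows faster.}

\emph{The $S_f$ are a variant of the $T_{\mathfrak m}$, with explicit graphs in place of sparse
random ones. The idea of building a Boolean algebra together with its ultrafilter, while
preserving a chain condition, is taken from \cite{notsimple} and \cite{U-amalg}. The use of lowness
in Claim \ref{c:fork}(1) is from \cite{U-low}. The property $\Cov$ is an ultrapower analogue of the
slalom invariants of \cite{GS}, and the coding of $F_\sigma$ orders in \S\ref{s:main} adapts
Rosendal's construction of a complete $K_\sigma$ quasi-order \cite{rosendal}.}
\end{disc}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preparation}

\begin{conv}
\emph{Theories are complete, countable and relational, and have infinite models.
$\N = \{1,2,\dots\}$, $\de$ is a regular ultrafilter on $\lambda$, and
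$\Omega = [\lambda]^{<\aleph_0}$. We say $\de$ is \emph{good for $T$} if $M^\lambda/\de$ is
$\lambda^+$-saturated for some, equivalently every \cite{keisler}, $M \models T$.
A set is \emph{small} if it has size at most $\lambda$. \emph{Internal} sets and functions are
ultraproducts of sets and functions, and \emph{hyperfinite} sets are ultraproducts of finite sets.
For each element $a$ of an ultraproduct we fix a representative $\langle a[t] : t < \lambda \rangle$.
A \emph{nonstandard integer} is an element of $\N^\lambda/\de$ outside $\N$, and functions on $\N$
are extended to $\N^\lambda/\de$ without comment.}
\end{conv}

By regularity, every small subset of an ultrapower is contained in a hyperfinite set.

\begin{defn}
$T$ is \emph{low} if it is simple and for each $\vp(\bar x,\bar y)$ there is $k$ such that, for
every indiscernible sequence $\langle \bar a_i : i < \omega \rangle$, the set
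$\{\vp(\bar x,\bar a_i) : i < \omega\}$ is consistent as soon as every $k$ of its members are.
\end{defn}

This agrees with Buechler's definition \cite{buechler}; see \cite[Theorem 2.1]{U-low}. Stable
theories are low \cite{buechler}. In simple theories we use the basic calculus of forking,
including Kim's lemma and the equality of forking and dividing \cite{kim}.

\begin{defn}
$\de$ has $\Sep$ if, whenever $A^+, A^-$ are disjoint small subsets of a $\de$-ultrapower, some
internal set contains $A^+$ and is disjoint from $A^-$. It is \emph{flexible} if, for every
nonstandard integer $m$, each small subset of a $\de$-ultrapower is contained in an internal set of
internal size at most $m$.
\end{defn}

\begin{thm-lit} \label{t:A}
\emph{(1)} If $\de$ is good for some unstable theory, then it is good for the random graph, and so
has $\Sep$ \cite[5.3]{mm}.
\emph{(2)} If $\de$ is good for some theory which is not low, then $\de$ is flexible
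\emph{(}\cite[\S 8]{mm} for simple non-low theories and for $TP_2$, and \cite{cofinality} for
$SOP_2$\emph{)}.
\end{thm-lit}

\begin{obs} \label{o:lcf}
If $\de$ has $\Sep$, every small set of nonstandard integers has a nonstandard lower bound.
\end{obs}

\begin{proof}
We may assume the set is nonempty. Choose an internal $Z \supseteq \N$ disjoint from it, and take
the least integer outside $Z$.
\end{proof}

Write $\bigoplus_i T_i$ for the theory of the disjoint union of models of countably many theories
$T_i$, in disjoint languages and with a predicate for each summand.

\begin{obs} \label{o:sum}
$\de$ is good for $\bigoplus_i T_i$ if and only if it is good for each $T_i$. If each $T_i$ is low,
so is $\bigoplus_i T_i$.
\end{obs}

\begin{proof}
A $1$-type lying in one summand is determined by its restriction to that summand. A nonalgebraic
$1$-type over a small set $A$ lying in no summand is realized by any element which is outside a
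hyperfinite $K \supseteq A$ and belongs to a summand of nonstandard index. This gives the first
statement.

Simplicity of the sum follows from local character in each summand. Every formula is a disjunction
of, say, $L$ conjunctions of formulas about separate summands (regard the remaining elements as one
more summand, a pure set). If $k$ is a lowness bound for all the conjuncts, then $Lk$ is a bound for
the formula, by the pigeonhole principle and indiscernibility.
\end{proof}

Next we fix the language of growth rates. Exponents on functions denote iteration.

\begin{defn}
A \emph{growth function} is a strictly increasing $f : \N \to \N$ with $f(d) \geq 2^{d^3}$ for all
$d$. From now on $F$ denotes a nonempty countable set of growth functions, and $\langle F \rangle$
its closure under composition. For $h : \N \to \N$, write $h \preceq F$ if $h \leq N$ pointwise for
some $N \in \langle F \rangle$.
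\end{defn}

The class $\{h : h \preceq F\}$ contains the polynomials and $d \mapsto 2^d$. It is closed under
composition, sums, products and changes at finitely many arguments. Indeed, any two members of
$\langle F \rangle$ lie below their composition $N$, both $2N(d)$ and $N(d)\cdot N(d)$ are at most
$N(N(d))$, and $N^k(d) \geq k$.

Finally, we need the sunflower lemma in the following form, which results from the usual one by
the pigeonhole principle.

\begin{thm-lit}[Erd\H{o}s and Rado \cite{ER}] \label{t:sun}
For all finite $r$ and $c$ there is a polynomial $P$ with the following property. Among any $P(M)$
functions, repetitions allowed, with domains of size at most $r$ and values in a fixed set of size
$c$, there are $M$ whose domains form a $\Delta$-system and which agree on its root.
\end{thm-lit}

\section{Key covering properties} \label{s:cover}

In this section we define the theories $S_f$ and translate their saturation into a covering
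property which behaves well under composition.

\begin{defn}
For $h : \N \to \N$, we say $\de$ has $\Cov(h)$ when the following holds. Let $m$ be a nonstandard
integer, let $\langle E_d : d \geq m \rangle$ be an internal sequence of nonempty sets with
$|E_d| \leq h(d)$, and let $H$ be a small set of internal functions $\eta$ with $\eta(d) \in E_d$
for all $d \geq m$. Then there is an internal sequence $\langle \sigma_d : d \geq m \rangle$ with
\[ \sigma_d \subseteq E_d, \quad |\sigma_d| \leq d, \quad \eta(d) \in \sigma_d
\qquad (\eta \in H,\ d \geq m). \]
Here $d$ ranges over $\N^\lambda/\de$, and sizes are internal.
\end{defn}

\begin{claim} \label{c:comp}
\emph{(1)} If $\de$ has $\Cov(f)$ for all $f \in F$, then it has $\Cov(h)$ for all $h \preceq F$.
\emph{(2)} If $\de$ is flexible, then it has $\Cov(h)$ for all $h$.
\end{claim}

\begin{proof}
(1) The property passes to smaller functions, so it suffices to deduce $\Cov(f \circ f')$ from
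$\Cov(f)$ and $\Cov(f')$ when $f'$ is strictly increasing. Suppose $|E_d| \leq f(f'(d))$. Move
coordinate $d$ to coordinate $f'(d)$, and fill the unused coordinates above $f'(m)$ with
singletons. Now $\Cov(f)$ gives an internal sequence of sets $E'_d \subseteq E_d$, of size at most
$f'(d)$, with $\eta(d) \in E'_d$ for all $\eta \in H$. Apply $\Cov(f')$ to these.

(2) Choose an internal $K \supseteq H$ of size at most $m$, and put
$\sigma_d = E_d \cap \{\eta(d) : \eta \in K\}$.
\end{proof}

Let $f$ be a growth function. For $d \in \N$ let $p$ be the least prime with $p \geq f(d)$, so
$p \leq 2f(d)$. Let $V_d = \mathbb{F}_p^{d+1} \setminus \{0\}$, and write $v \sim w$ when the dot
product of $v$ and $w$ is zero. Let $Z_d = \{(1,r,\dots,r^d) : r \in \mathbb{F}_p\}$. Then:
\begin{enumerate}
\item[(a)] any set of at most $d$ elements of $V_d$ has a common $\sim$-neighbor;
\item[(b)] $|Z_d| \geq f(d)$, and each element of $V_d$ has at most $d$ neighbors in $Z_d$, since a
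nonzero polynomial of degree at most $d$ has at most $d$ roots;
\item[(c)] $|V_d| \leq (2f(d))^{d+1} \leq 2^{f(d)\cdot f(d)} \leq f(f(d))$.
\end{enumerate}
For $\eta, \rho \in \prod_d V_d$, write $\eta \sim \rho$ if $\eta(d) \sim \rho(d)$ for all $d$.

\begin{defn}
The language of $S_f$ has a binary relation $R$ and unary predicates $P_{d,v}$ for $d \in \N$,
$v \in V_d$. The universal theory $S^0_f$ says:
\begin{enumerate}
\item for each $d$ the predicates $P_{d,v}$ partition the domain, so that each element $a$ has a
\emph{label} $\eta_a \in \prod_d V_d$;
\item $R$ is symmetric and irreflexive, and $R(a,b)$ implies $\eta_a \sim \eta_b$.
\end{enumerate}
The theory $S_f$ adds the following scheme, for $D \in \N$ and $\rho \in \prod_{d \leq D} V_d$.
If $K^+ \subseteq K$ are finite, $|K^+| \leq D$, and $\eta_a(d) \sim \rho(d)$ for all $a \in K^+$
and $d \leq D$, then there is $b \notin K$ whose label extends $\rho$ and whose set of
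$R$-neighbors in $K$ is $K^+$.
\end{defn}

\begin{claim} \label{c:Sf}
$S_f$ is complete and eliminates quantifiers. It is unstable and low, and all forking comes from
equality.
\end{claim}

\begin{proof}
A witness for an instance of the scheme can be adjoined to any model of $S^0_f$, since by (a) the
sequence $\rho$ can be continued suitably at all $d > D$. So every model of $S^0_f$ extends to a
model of $S_f$. By compactness, an $\aleph_1$-saturated model of $S_f$ satisfies:
\begin{quote}
$(*)$ if $K^+ \subseteq K$ are finite and $\rho \in \prod_d V_d$ satisfies $\rho \sim \eta_a$ for all
$a \in K^+$, then some $b \notin K$ has label $\rho$ and has $K^+$ as its set of neighbors in $K$.
\end{quote}
Completeness and quantifier elimination follow by back-and-forth. By $(*)$, $R$ shatters any set of
elements sharing one label, so $S_f$ is unstable.

Let $\langle \bar a_i : i < \omega \rangle$ be an indiscernible sequence of possibly infinite
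tuples, and let $C$ be the set of entries which are constant along it. The sets
$\bar a_i \setminus C$ are pairwise disjoint, and corresponding entries have equal labels. Suppose
$\bar b \cap \bar a_0 \subseteq C$. Adjoin to $\bigcup_i \bar a_i$ a new copy of
$\bar b \setminus C$, joined to each $\bar a_i$ as the original is to $\bar a_0$. The result is a
model of $S^0_f$. So the copies of $\tp(\bar b/\bar a_0)$ over the $\bar a_i$ have a common
realization. It follows that $\tp(\bar b/B)$ never divides over $\bar b \cap B$, and $S_f$ is simple.

For lowness, suppose $\bar x$ has length $r$ and $\bar b$ satisfies $\vp(\bar x,\bar a_i)$ for all
$i \leq r$. Then $\bar b$ misses one of the $r+1$ sets $\bar a_i \setminus C$, and the previous
paragraph shows that $\{\vp(\bar x,\bar a_i) : i < \omega\}$ is consistent.
\end{proof}

\begin{lemma} \label{l:cov}
\emph{(1)} If $\de$ is good for $S_f$, then it has $\Sep$ and $\Cov(f)$.
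\emph{(2)} If $\de$ has $\Sep$ and $\Cov(f \circ f)$, then it is good for $S_f$.
\end{lemma}

\begin{proof}
Let $M \models S_f$ be $\aleph_1$-saturated. Each $a \in M^\lambda/\de$ has an internal label
$\eta_a$, the class of $\langle \eta_{a[t]} : t < \lambda \rangle$.

(1) $\Sep$ holds by Theorem \ref{t:A}. Let $m$, $\langle E_d : d \geq m \rangle$ and $H$ be given.
By (b) we may assume $E_d \subseteq Z_d$. Fix $\langle v_d : d \in \N \rangle \in \prod_d V_d$. For
$\eta \in H$ choose $a_\eta \in M^\lambda/\de$ whose internal label is $v_d$ at $d < m$ and
$\eta(d)$ at $d \geq m$. Any finitely many of the $a_\eta$ have a common $R$-neighbor, by (a) and
$(*)$: at a coordinate $d < m$ their labels take one value, and at a coordinate $d \geq m$ they take
fewer than $d$ values. So some $b$ realizes $\{R(x,a_\eta) : \eta \in H\}$. By (b), the sets
$\sigma_d = \{v \in E_d : v \sim \eta_b(d)\}$ are as required.

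(2) Let $p(x)$ be a nonalgebraic complete type over a small set $A$. By quantifier elimination it
is determined by a label $\rho \in \prod_{d \in \N} V_d$ and the set
$A^+ = \{a \in A : R(x,a) \in p\}$. For $a \in A^+$ we have $\eta_a(d) \sim \rho(d)$ for all standard
$d$, hence by overspill for all $d$ below some nonstandard integer. By Observation \ref{o:lcf} a
single nonstandard $m$ works for all $a \in A^+$.

By (c) and $\Cov(f \circ f)$ there is an internal sequence of sets $\sigma_d \subseteq V_d$, for
$d \geq m$, with $|\sigma_d| \leq d$ and $\eta_a(d) \in \sigma_d$ for all $a \in A^+$. Define an
internal label $\rho'$ by letting $\rho'(d) = \rho(d)$ for $d < m$, and letting $\rho'(d)$ be a
common neighbor of $\sigma_d$ for $d \geq m$. Then $\eta_a \sim \rho'$ for all $a \in A^+$.

Choose a hyperfinite $K \supseteq A$ and, by $\Sep$, an internal $K^+ \subseteq K$ with
$K^+ \cap A = A^+$. Shrinking $K^+$, we may assume $\eta_a \sim \rho'$ for all $a \in K^+$. Applying
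$(*)$ at each index gives $b \notin K$ with label $\rho'$ whose set of neighbors in $K$ is $K^+$.
This $b$ realizes $p$.
\end{proof}

\begin{concl} \label{c:reduce}
If $\de$ is good for $S_{f'}$ for all $f' \in F$, and $f \preceq F$ is a growth function, then $\de$
is good for $S_f$.
\end{concl}

\begin{proof}
Combine Lemma \ref{l:cov} and Claim \ref{c:comp}(1), noting that $f \circ f \preceq F$.
\end{proof}

\section{Separation of variables and $F$-ultrafilters} \label{s:sep}

We now build the ultrafilters. As usual, the main work takes place on a Boolean algebra, and is
transferred to $\lambda$ by the existence theorem for separation of variables. Recall that a filter
$\de_0$ on $\lambda$ is \emph{good} if for every decreasing family
$\langle C_s : s \in \Omega \rangle$ in $\de_0$ there are $C'_\alpha \in \de_0$, for
$\alpha < \lambda$, with $\bigcap_{\alpha \in s} C'_\alpha \subseteq C_s$ for all nonempty $s$.

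\begin{thm-lit}[Malliaris and Shelah {\cite[Theorem 8.1]{dividing}}] \label{t:exist}
Let $\ba$ be a complete c.c.c. Boolean algebra of size at most $2^\lambda$. There is a surjective
homomorphism $\jj : \mcp(\lambda) \to \ba$ such that $\de_0 = \jj^{-1}(1)$ is a regular good filter.
\end{thm-lit}

\begin{defn} \label{d:bounded}
Let $\ba$ be a complete Boolean algebra.
\begin{enumerate}
\item A \emph{pattern} is a family $\bar\mc = \langle \mc_s : s \in \Omega \rangle$ of nonzero
elements with $\mc_\emptyset = 1$ and $\mc_s \leq \mc_r$ whenever $r \subseteq s$.
\item The pattern is \emph{$F$-bounded} if one can write $\mc_s = \bigvee_{\ell < \omega} \mc_{s,\ell}$
and find functions $N_\ell \preceq F$ such that, for all $\ell$, all $q \in \N$ and all
$s_1, \dots, s_{N_\ell(q)} \in \Omega$,
\begin{equation} \label{e:bounded}
\bigwedge_{i} \mc_{s_i,\ell} \ \leq \ \bigvee_{|I| = q} \mc_{s_I},
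\qquad \text{where } s_I = \bigcup_{i \in I} s_i .
\end{equation}
Here $I$ ranges over subsets of $\{1,\dots,N_\ell(q)\}$.
\item A set $Q \subseteq \ba \setminus \{0\}$ is \emph{$N$-linked} if, for every $q$, among any $N(q)$
members of $Q$, repetitions allowed, some $q$ have nonzero meet.
\end{enumerate}
\end{defn}

Increasing $N_\ell$ preserves \eqref{e:bounded}, so we may always take $N_\ell \in \langle F \rangle$.

\begin{lemma} \label{l:algebra}
For every infinite $\lambda$ and every $F$ there are a complete Boolean algebra $\ba$ of size at most
$2^\lambda$ and an ultrafilter $\de_*$ on $\ba$ such that:
\begin{enumerate}
\item $\ba \setminus \{0\}$ is a union of countably many sets, each $N$-linked for some
$N \preceq F$; in particular $\ba$ is c.c.c.;
\item some maximal antichain $\langle \me_n : n \in \N \rangle$ has no member in $\de_*$;
\item for every $F$-bounded pattern $\bar\mc$ with all terms in $\de_*$, there are
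$\bu_\alpha \in \de_*$, for $\alpha < \lambda$, such that
$\bigwedge_{\alpha \in s} \bu_\alpha \leq \mc_s$ for all $s \in \Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Our first task is to handle a single pattern $\bar\mc$ in a complete algebra $\ba$. Order the pairs
$(\mb,s)$ with $0 < \mb \leq \mc_s$ by letting $(\mb',s') \leq (\mb,s)$ when $\mb' \leq \mb$ and
$s' \supseteq s$. Let $\ba[\bar\mc]$ be the Boolean completion of this order. The map
$\mb \mapsto (\mb,\emptyset)$ identifies $\ba$ with a complete subalgebra, because $(\mb',\emptyset)$
is compatible with $(\mb,s)$ whenever $0 < \mb' \leq \mb$. Put
$\bu_\alpha = (\mc_{\{\alpha\}},\{\alpha\})$ and $\bu_s = \bigwedge_{\alpha \in s} \bu_\alpha$.
Finitely many pairs $(\mb_i,s_i)$ have a lower bound exactly when
$\mb = \bigwedge_i \mb_i \wedge \mc_{\bigcup_i s_i}$ is nonzero, and then $(\mb,\bigcup_i s_i)$ is the
greatest one. Hence $\bu_s \leq \mc_s$, the nonzero elements $\mb \wedge \bu_s$ with $\mb \in \ba$ are
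dense in $\ba[\bar\mc]$, and
\begin{equation} \label{e:step}
\mb \wedge \bu_s > 0 \iff \mb \wedge \mc_s > 0 \qquad (\mb \in \ba).
\end{equation}
In particular, an ultrafilter on $\ba$ containing every $\mc_s$ extends to an ultrafilter on
$\ba[\bar\mc]$ containing every $\bu_\alpha$.

\smallskip
Our second task is to prove (1) for any iteration of this step. So let
$\langle \ba_\gamma : \gamma \leq \theta \rangle$ be as follows. We start with $\ba_0 = \mcp(\N)$,
with atoms $\me_n$. At successors, $\ba_{\gamma+1} = \ba_\gamma[\bar\mc^\gamma]$, where
$\bar\mc^\gamma$ is an $F$-bounded pattern in $\ba_\gamma$ with witnesses $\mc^\gamma_{s,\ell}$ and
$N^\gamma_\ell \in \langle F \rangle$; call the new elements $\bu^\gamma_s$. At limits we take the
completion of the union. Each $\ba_\gamma$ is then a complete subalgebra of all later ones.

Consider objects $\pi = (n, \langle (s_\gamma,\ell_\gamma) : \gamma \in w \rangle)$, where $n \in \N$,
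$w \subseteq \theta$ is finite, $s_\gamma \in \Omega$ and $\ell_\gamma < \omega$. Put
\[ [\pi \rstr \beta] = \me_n \wedge \bigwedge_{\gamma \in w \cap \beta} \bu^\gamma_{s_\gamma}
\in \ba_\beta, \qquad [\pi] = [\pi \rstr \theta]. \]
Call $\pi$ a \emph{condition} if $[\pi \rstr \gamma] \leq \mc^\gamma_{s_\gamma,\ell_\gamma}$ for all
$\gamma \in w$. In this case $[\pi] > 0$, by \eqref{e:step}.

The elements $[\pi]$, for conditions with $w \subseteq \beta$, are dense in $\ba_\beta$. This is clear
for $\beta = 0$, and follows by induction at limits. At $\beta = \gamma+1$, suppose
$\mb \in \ba_\gamma$ and $\mb \wedge \bu^\gamma_s > 0$. Then $\mb \wedge \mc^\gamma_{s,\ell} > 0$ for
some $\ell$. Choose a condition below this element with $w \subseteq \gamma$, and add $(s,\ell)$ at
$\gamma$.

The \emph{shape} of a condition consists of $n$ and the list of the pairs
$(\ell_\gamma, N^\gamma_{\ell_\gamma})$, for $\gamma \in w$ in increasing order. There are countably
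many shapes. Fix one, with functions $N_1, \dots, N_r$. It suffices to show that the set of elements
lying above a condition of this shape is $N$-linked for some $N \preceq F$.

Given $q$, let $M_r = q$ and $M_{\nu-1} = N_\nu(M_\nu)$, so $M_0 \geq \dots \geq M_r$. Apply Theorem
\ref{t:sun} to the functions which send each $\gamma \in w$ to its position in $w$. Among any $P(M_0)$
conditions of our shape we find $M_0$ conditions $\pi_i$ whose sets $w_i$ form a $\Delta$-system, and
in which each element of the root has the same position. Write $s^i_\gamma$ for the finite set which
$\pi_i$ assigns to $\gamma$.

We go through the ordinals $\gamma \in \bigcup_i w_i$ in increasing order. On arriving at $\gamma$ we
have a set $I$ of indices and a nonzero $\mb \in \ba_\gamma$ such that $\mb \leq [\pi_i \rstr \gamma]$
for all $i \in I$. Initially $\mb = \me_n$ and $I$ consists of all $M_0$ indices.

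Suppose $\gamma$ is outside the root, so it belongs to just one $w_i$. If $i \notin I$, do nothing.
If $i \in I$, then $\mb \leq \mc^\gamma_{s^i_\gamma}$, and we replace $\mb$ by
$\mb \wedge \bu^\gamma_{s^i_\gamma}$, which is nonzero by \eqref{e:step}.

Suppose $\gamma$ is in the root, in position $\nu$. Inductively $|I| \geq M_{\nu-1} = N_\nu(M_\nu)$.
All the $\pi_i$ use the same $\ell$ at $\gamma$, and $\mb \leq \mc^\gamma_{s^i_\gamma,\ell}$ for
$i \in I$. By \eqref{e:bounded} there is $J \subseteq I$ of size $M_\nu$ such that
$\mb \wedge \mc^\gamma_s > 0$, where $s = \bigcup_{i \in J} s^i_\gamma$. Replace $I$ by $J$, and $\mb$
by $\mb \wedge \bu^\gamma_s > 0$.

At the end $|I| \geq q$ and $0 < \mb \leq [\pi_i]$ for all $i \in I$. So
$N = P \circ N_1 \circ \dots \circ N_r \preceq F$ works. An $N$-linked set contains no antichain of
size $N(2)$, so $\ba_\theta$ is c.c.c. If $|\theta| \leq 2^\lambda$, there are at most $2^\lambda$
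conditions, and so $|\ba_\theta| \leq (2^\lambda)^{\aleph_0} = 2^\lambda$.

\smallskip
Our third task is the bookkeeping. We use an iteration made of $\lambda^+$ consecutive blocks, each of
length $2^\lambda$, and choose increasing ultrafilters $\de_\gamma^*$ on $\ba_\gamma$ along the way.
Let $\de^*_0$ be nonprincipal. If a block begins at $\beta$, then the algebra $\ba_\beta$ has at most
$2^\lambda$ $F$-bounded patterns with all terms in $\de^*_\beta$, and we treat each of them during the
block. They remain $F$-bounded in the later algebras. At a successor step we put all the
$\bu^\gamma_\alpha$ into $\de^*_{\gamma+1}$. At a limit we take any ultrafilter extending the earlier
ones.

Let $\ba$ and $\de_*$ be the final algebra and ultrafilter. Clauses (1) and (2) hold. By the c.c.c.,
and since the length has cofinality $\lambda^+$, every subset of $\ba$ of size at most $\lambda$ lies
in the algebra at the beginning of some block. This applies to an $F$-bounded pattern together with its
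witnesses, and (3) follows.
\end{proof}

\begin{defn}
An \emph{$F$-ultrafilter} on $\lambda$ is an ultrafilter $\de = \jj^{-1}(\de_*)$, where $\ba$ and
$\de_*$ are as in Lemma \ref{l:algebra} and $\jj$ is as in Theorem \ref{t:exist}.
\end{defn}

Thus $F$-ultrafilters exist on every infinite $\lambda$. They are regular, since they extend $\de_0$.
The next claim is the part of separation of variables \cite{dividing} which we need.

\begin{claim} \label{c:lift}
Let $\de$ be an $F$-ultrafilter, and let $B_s \subseteq \lambda$ for $s \in \Omega$. Suppose there is an
$F$-bounded pattern $\bar\mc$ in $\de_*$ with $\mc_s \leq \jj(B_s)$ for all $s$, and
$B_\emptyset = \lambda$. Then there is a map $t \mapsto s(t) \in \Omega$ such that $t \in B_{s(t)}$ for
all $t$, and $\{t : \alpha \in s(t)\} \in \de$ for all $\alpha < \lambda$.
\end{claim}

\begin{proof}
Take $\bu_\alpha$ from Lemma \ref{l:algebra}(3), and choose $X_\alpha$ with
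$\jj(X_\alpha) = \bu_\alpha$. The sets
\[ C_s = \bigcap_{r \subseteq s} \Big( B_r \cup \big( \lambda \setminus
\bigcap_{\alpha \in r} X_\alpha \big) \Big) \]
belong to $\de_0$ and form a decreasing family. Let $C'_\alpha \in \de_0$ be given by goodness. By
regularity of $\de_0$ we may assume that each $t$ lies in only finitely many $C'_\alpha$. Put
$s(t) = \{\alpha : t \in X_\alpha \cap C'_\alpha\}$. If $s(t) \neq \emptyset$, then $t$ lies in
$C_{s(t)}$ and in $\bigcap_{\alpha \in s(t)} X_\alpha$, and hence in $B_{s(t)}$.
\end{proof}

\section{The saturation condition} \label{s:sat}

In this section $\de$ is an $F$-ultrafilter. We show that it solves three kinds of problems, by finding
an $F$-bounded pattern in each.

\begin{claim} \label{c:sepcov}
$\de$ has $\Sep$, and has $\Cov(h)$ for every $h \preceq F$.
\end{claim}

\begin{proof}
In both cases we define a decreasing family $\langle B_s : s \in \Omega \rangle$ in $\de$, and put
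$\mc_s = \jj(B_s)$. We let $\mc_{s,\ell} = \mc_s$ if $|s| = \ell$, and $\mc_{s,\ell} = 0$ otherwise. To
verify \eqref{e:bounded} it then suffices to find $N_\ell \preceq F$ such that, whenever
$|s_i| = \ell$ and $t \in B_{s_i}$ for $1 \leq i \leq N_\ell(q)$, we have $t \in B_{s_I}$ for some $I$ of
size $q$.

For $\Sep$, list $A^+ \cup A^-$ as $\langle a_\alpha : \alpha < \lambda \rangle$, allowing repetitions,
and give each $\alpha$ the sign of the set containing $a_\alpha$. Let $B_s$ be the set of $t$ such that
$a_\alpha[t] \neq a_\beta[t]$ whenever $\alpha, \beta \in s$ have opposite signs. If $t \in B_{s_i}$,
the signs define a function on $\{a_\alpha[t] : \alpha \in s_i\}$. Functions whose domains form a
$\Delta$-system, and which agree on the root, have a common extension. So by Theorem \ref{t:sun} we may
take $N_\ell$ to be a polynomial. With $s(t)$ from Claim \ref{c:lift}, the sets
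$\{a_\alpha[t] : \alpha \in s(t),\ a_\alpha \in A^+\}$ define an internal set separating $A^+$ from $A^-$.

For $\Cov(h)$ we may assume $h \in \langle F \rangle$. List $H$ as
$\langle \eta_\alpha : \alpha < \lambda \rangle$. Choose representatives so that $|E_d[t]| \leq h(d)$
and $\eta_\alpha[t](d) \in E_d[t]$ for all $t$ and all $d \geq m[t]$. Let
\[ B_s = \big\{ t : |\{\eta_\alpha[t](d) : \alpha \in s\}| \leq d \text{ for all } d \geq m[t] \big\}. \]
This set contains $\{t : m[t] \geq |s|\}$, so it belongs to $\de$. Put
\[ N_\ell(q) = q \prod_{d < q\ell} (h(d))^\ell, \]
so that $N_\ell \preceq F$. Suppose $t \in B_{s_i}$ and $|s_i| = \ell$ for $1 \leq i \leq N_\ell(q)$. By
the pigeonhole principle, there is a set $I$ of $q$ indices $i$ which have the same array
\[ \langle \eta_\alpha[t](d) : \alpha \in s_i,\ m[t] \leq d < q\ell \rangle, \]
where $s_i$ is listed in increasing order. At coordinates $d < q\ell$, the set $s_I$ yields the same
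values as a single $s_i$ with $i \in I$. At coordinates $d \geq q\ell$, it yields at most
$|s_I| \leq d$ values. So $t \in B_{s_I}$. With $s(t)$ from Claim \ref{c:lift}, the sets
$\sigma_d[t] = \{\eta_\alpha[t](d) : \alpha \in s(t)\}$ are as required.
\end{proof}

We turn to an arbitrary low theory $T$. Below, $x$ is a single variable, $y$ is a finite tuple of
variables, and $z$ is a fixed $\omega$-tuple of variables, of which each formula uses finitely many.

\begin{defn}
A pair of formulas $(\vp(x,y,z), \psi(y,z))$ is \emph{safe} if, whenever $\psi(a,c)$ holds in a model
of $T$, the formula $\vp(x,a,c)$ does not fork over $c$.
\end{defn}

Both parts of the next claim are known. We give proofs for completeness.

\begin{claim} \label{c:fork}
Let $T$ be low, and suppose $\vp(x,a_0,c)$ does not fork over $c$.
\begin{enumerate}
\item There is $\psi \in \tp(a_0,c)$ such that $(\vp,\psi)$ is safe.
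\item If $\langle a_i : i < \omega \rangle$ is indiscernible over $c$, then for each $q$ the formula
$\bigwedge_{i<q} \vp(x,a_i,c)$ does not fork over $c$.
\end{enumerate}
\end{claim}

\begin{proof}
(1) Let $k$ be a lowness bound for $\vp$. Then $\vp(x,a,c')$ divides over $c'$ if and only if some
$c'$-indiscernible sequence $\langle a'_i : i < \omega \rangle$ with $a'_0 = a$ satisfies
$\neg \exists x \bigwedge_{i<k} \vp(x,a'_i,c')$. By compactness this is a closed condition on
$\tp(a,c')$. So its complement is open.

(2) Extend the sequence to a $c$-indiscernible sequence of order type $\omega + \omega^*$, and let $J$
be the added part. The consecutive blocks of length $q$ in $\langle a_i : i < \omega \rangle$ form a
Morley sequence over $cJ$, because the type of each block over $cJ$ and the earlier blocks is finitely
satisfiable in $J$.

Choose $b \models \vp(x,a_0,c)$ independent from $a_0 J$ over $c$, and let
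$r(x,y) = \tp(b,a_0/cJ)$. Since $r(x,a_0)$ does not divide over $cJ$, the set
$\bigcup_{i<\omega} r(x,a_i)$ is consistent. By Kim's lemma, applied to the sequence of blocks,
$\bigcup_{i<q} r(x,a_i)$ does not fork over $cJ$. Realize it by some $b'$ independent from
$a_0 \dots a_{q-1}$ over $cJ$. As $b'$ and $b$ have the same type over $cJ$, the element $b'$ is
independent from $J$ over $c$. By transitivity it is independent from $a_0 \dots a_{q-1}$ over $c$.
\end{proof}

\begin{lemma} \label{l:ramsey}
Let $T$ be low, let $(\vp,\psi)$ be safe, and let $q \in \N$. There are $N \geq q$ and
$\psi'(y_1,\dots,y_q,z)$ such that $(\bigwedge_{i=1}^q \vp(x,y_i,z), \psi')$ is safe and
\[ T \vdash \ \bigwedge_{i=1}^N \psi(y_i,z) \ \rightarrow
\bigvee_{1 \leq i_1 < \dots < i_q \leq N} \psi'(y_{i_1},\dots,y_{i_q},z). \]
\end{lemma}

\begin{proof}
Let $\Psi$ be the set of $\psi'$ which form a safe pair with $\bigwedge_{i=1}^q \vp(x,y_i,z)$. It is
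closed under finite disjunctions. So if the lemma fails, compactness gives $c$ and
$\langle a_i : i < \omega \rangle$ such that every $\psi(a_i,c)$ holds, but no increasing $q$-tuple from
the sequence satisfies, together with $c$, a member of $\Psi$. By Ramsey's theorem and compactness we
may take the sequence indiscernible over $c$. By Claim \ref{c:fork}(2),
$\bigwedge_{i<q} \vp(x,a_i,c)$ does not fork over $c$. This contradicts Claim \ref{c:fork}(1).
\end{proof}

\begin{defn}
Let $N_{\vp,\psi}(q)$ be the least $N$ as in Lemma \ref{l:ramsey}. We say that $F$ \emph{controls} the
low theory $T$ if $N_{\vp,\psi} \preceq F$ for every safe pair $(\vp,\psi)$.
\end{defn}

There are only countably many safe pairs, up to renaming $y$. Some growth function $g$ eventually
dominates all the $N_{\vp,\psi}$. Hence \emph{every low theory is controlled by some singleton
$\{g\}$}, and then also by every $F$ with $g \preceq F$.

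\begin{theorem} \label{t:sat}
If $F$ controls the low theory $T$, then every $F$-ultrafilter is good for $T$.
\end{theorem}

\begin{proof}
Let $M \models T$, and let $p(x) = \{\vp_\alpha(x) : \alpha < \lambda\}$ be a complete type over a
nonempty small set $A \subseteq M^\lambda/\de$. By local character there is an $\omega$-tuple $c$ from
$A$ over which $p$ does not fork. For $s \in \Omega$ let $\vp_s = \bigwedge_{\alpha \in s} \vp_\alpha$.

If $\chi$ is a formula with parameters in $A$, let $\chi[t]$ be the result of replacing each parameter
$a$ by $a[t]$. For a sentence $\chi$, put $\|\chi\| = \jj(\{t : M \models \chi[t]\})$. Write
$\chi(x) \Rightarrow \chi'(x)$ if $M \models \forall x (\chi[t] \rightarrow \chi'[t])$ for every $t$. Let
$B_s = \{t : M \models \exists x\, \vp_s[t]\}$.

For each of the countably many safe pairs $\tau = (\vp,\psi)$, define
\[ \mc_{s,\tau} = \bigvee \big\{ \|\psi(a,c)\| : a \text{ is a tuple from } A
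\text{ and } \vp(x,a,c) \Rightarrow \vp_s \big\},
\qquad \mc_s = \bigvee_\tau \mc_{s,\tau}. \]
We check the hypotheses of Claim \ref{c:lift}.

If $r \subseteq s$ then $\vp_s \Rightarrow \vp_r$, so $\mc_s \leq \mc_r$. The safe pair consisting of
$x = x$ and a tautology shows $\mc_\emptyset = 1$. Since $\vp_s$ does not fork over $c$, Claim
\ref{c:fork}(1) and \L o\'s's theorem give $\mc_s \in \de_*$. If $(\vp,\psi)$ is safe and
$M \models \psi(a[t],c[t])$, then $\vp(x,a[t],c[t])$ is non-forking, and so is satisfied in $M$.
Therefore $\mc_s \leq \jj(B_s)$.

To see that $\bar\mc$ is $F$-bounded, fix $\tau = (\vp,\psi)$ and $q$. Let $N = N_{\vp,\psi}(q)$, and
let $\psi'$ be given by Lemma \ref{l:ramsey}. Given $s_1, \dots, s_N$, the distributive law expresses
$\bigwedge_i \mc_{s_i,\tau}$ as the join of the elements $\bigwedge_i \|\psi(a_i,c)\|$, where
$\vp(x,a_i,c) \Rightarrow \vp_{s_i}$ for each $i$. For any such choice of $a_1, \dots, a_N$,
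\[ \bigwedge_{i=1}^N \|\psi(a_i,c)\| \ \leq
\bigvee_{I = \{i_1 < \dots < i_q\}} \|\psi'(a_{i_1},\dots,a_{i_q},c)\|. \]
The term indexed by $I$ is at most $\mc_{s_I}$, because $\psi'$ forms a safe pair with the conjunction
of $q$ copies of $\vp$, and $\bigwedge_{i \in I} \vp(x,a_i,c) \Rightarrow \vp_{s_I}$. This proves
\eqref{e:bounded}, with the function $N_{\vp,\psi} \preceq F$.

Now take $s(t)$ from Claim \ref{c:lift}, and choose $b[t] \in M$ satisfying $\vp_{s(t)}[t]$. Then $b$
realizes $p$.
\end{proof}

\section{The non-saturation condition} \label{s:nonsat}

We now show that the chain condition keeps an $F$-ultrafilter from covering at any faster rate.

\begin{claim} \label{c:nonsat}
Let $\de$ be an $F$-ultrafilter on $\lambda \geq 2^{\aleph_0}$. If $\de$ has $\Cov(h)$, then
$h \preceq F$.
\end{claim}

\begin{proof}
Let $\langle \me_n : n \in \N \rangle$ be the antichain of Lemma \ref{l:algebra}(2). Choose disjoint
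sets $Y_n \subseteq \lambda$ with $\jj(Y_n) = \me_n$. The complement of their union is sent by $\jj$ to
an element disjoint from every $\me_n$, that is, to $0$. So we may assume the $Y_n$ partition
$\lambda$. Put $m[t] = n$ for $t \in Y_n$. No $Y_n$ belongs to $\de$, so $m$ is nonstandard.

Let $E_d = \{1,\dots,h(d)\}$, and let $H$ be the compact space $\prod_{d \in \N} E_d$. We regard its
points as internal functions. As $|H| \leq \lambda$, the property $\Cov(h)$ gives sets $\sigma_d[t]$, of
size at most $d$, such that for every $\eta \in H$,
\[ X_\eta = \{t : \eta(d) \in \sigma_d[t] \text{ for all } d \geq m[t]\} \in \de. \]
For each $\eta$ there is $n$ with $\jj(X_\eta \cap Y_n) > 0$, and this element lies in one of the
countably many sets $Q$ of Lemma \ref{l:algebra}(1). By the Baire category theorem we can fix $n$ and
$Q$ such that
\[ H' = \{\eta \in H : \jj(X_\eta \cap Y_n) \in Q\} \]
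is dense in some basic open set. So for all large $d$, the members of $H'$ take all $h(d)$ values at
$d$. Let $N \preceq F$ be such that $Q$ is $N$-linked.

Suppose that $d \geq n$ is large in this sense and $h(d) \geq N(d+1)$. Choose $N(d+1)$ members of $H'$
with distinct values at $d$. For some $d+1$ of them, the elements $\jj(X_\eta \cap Y_n)$ have nonzero
meet, so the sets $X_\eta \cap Y_n$ have a common point $t$. Since $m[t] = n \leq d$, the set
$\sigma_d[t]$ contains $d+1$ distinct values, a contradiction.

Hence $h(d) < N(d+1)$ for all large $d$, and $h \preceq F$.
\end{proof}

\begin{concl} \label{c:exact}
Let $\de$ be an $F$-ultrafilter on $\lambda \geq 2^{\aleph_0}$. Then $\de$ is good for every low theory
controlled by $F$. For a growth function $f$, it is good for $S_f$ if and only if $f \preceq F$.
\end{concl}

\begin{proof}
The first statement is Theorem \ref{t:sat}. The second follows from Lemma \ref{l:cov} and Claims
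\ref{c:sepcov} and \ref{c:nonsat}.
\end{proof}

\section{Continuum many classes above every low theory} \label{s:main}

Write $S_F = \bigoplus_{f \in F} S_f$. Once their growth rates are fast enough to control $T$, the
theories $T \oplus S_F$ are ordered exactly as those rates are.

\begin{theorem} \label{t:compare}
Let $T$ be low and let $F, F'$ be nonempty countable sets of growth functions, where $F'$ controls $T$.
Then $T \oplus S_F \tlf T \oplus S_{F'}$ if and only if $f \preceq F'$ for all $f \in F$.
\end{theorem}

\begin{proof}
If $f \preceq F'$ for all $f \in F$, apply Conclusion \ref{c:reduce} and Observation \ref{o:sum}.
Otherwise, by Conclusion \ref{c:exact}, an $F'$-ultrafilter on $2^{\aleph_0}$ is good for
$T \oplus S_{F'}$ but not for $S_F$.
\end{proof}

\begin{theorem} \label{t:low}
If $T$ is low and controlled by $F$, then $S_f \tlf T$ implies $f \preceq F$. If $T$ is not low, then
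$S_f \tlf T$ for every growth function $f$. Thus the non-low theories are exactly the upper bounds of the
family of all $S_f$.
\end{theorem}

\begin{proof}
The first statement follows from Conclusion \ref{c:exact}. If $T$ is not low, then it is unstable, so by
Theorem \ref{t:A} any $\de$ which is good for $T$ is flexible and has $\Sep$. By Claim \ref{c:comp}(2)
and Lemma \ref{l:cov}(2), $\de$ is good for every $S_f$. (For related theories, this use of flexibility
appears in \cite[\S 4]{hyperseq}.) Finally, since $\langle F \rangle$ is countable, some growth function
$f$ has $f \not\preceq F$.
\end{proof}

It remains to code $F_\sigma$ orders by growth rates.

\begin{lemma} \label{l:code}
Let $g$ be a growth function, and let $\leq$ be an $F_\sigma$ quasi-order on a compact metrizable space
$X$. There is a Borel map $x \mapsto f_x$ from $X$ to the growth functions such that $f_x \geq g$ and,
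for all $x, y_0, y_1, \ldots \in X$,
\[ f_x \preceq \{f_{y_i} : i < \omega\} \iff x \leq y_i \text{ for some } i. \]
\end{lemma}

\begin{proof}
Write $\leq$ as a union of closed relations $C_k$, $k < \omega$. Let $R_0$ be the diagonal and let
$R_{k+1} = (R_k \circ R_k) \cup C_k$. The $R_k$ are compact and increasing, and their union is $\leq$.

Let $\langle (K_n,j_n) : n < \omega \rangle$ list all pairs consisting of the closure of a member of a
fixed countable base and an element of $\omega$. Let $r_n(x)$ be the least $k \leq j_n$ such that either
$k = j_n$, or $(z,x) \in R_k$ for some $z \in K_n$. Each $r_n$ is a Borel function. Put
\[ w_x(n) = 2^{j_n - r_n(x)}, \qquad L_n = 2^{j_n}. \]
Divide $\N$ into blocks $[d_n,d_{n+1})$, where $d_0 = 1$ and $d_{n+1} = g^{L_n}(d_n)$. For $d$ in the
$n$th block define
\[ h_x(d) = \min \{ g^{w_x(n)}(d),\ d_{n+1} \}, \qquad f_x(d) = g(d) + h_x(d). \]
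The function $h_x$ is nondecreasing and $h_x(d) > d$. So $f_x \geq g$ is a growth function.

Suppose $x \leq y$, say $(x,y) \in R_m$. Then $r_n(y) \leq r_n(x) + m + 1$ for all $n$. So
$w_x(n) \leq k\, w_y(n)$ for all $n$, where $k = 2^{m+1}$. For $d$ in the $n$th block, the iterates of
$h_y$ agree with those of $g^{w_y(n)}$ until they reach $d_{n+1}$. Hence
\[ h_y^k(d) \geq \min \{ g^{k w_y(n)}(d),\ d_{n+1} \} \geq h_x(d). \]
Therefore $f_x \leq g + f_y^k$, and $f_x \preceq \{f_y\}$.

Conversely, suppose $x \not\leq y_i$ for all $i$. Let $N$ be a composition of $k$ functions $f_{y_i}$,
with the indices $i$ coming from a finite set $J$. The set
\[ \{z : (z,y_i) \in R_k \text{ for some } i \in J\} \]
is closed and omits $x$. Choose $n$ such that $K_n$ contains $x$ and misses this set, and $j_n = k+1$.
Then $w_x(n) = L_n \geq 2k$, while $w_{y_i}(n) = 1$ for $i \in J$. So on the $n$th block we have
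$f_{y_i} \leq 2g \leq g \circ g$ for $i \in J$. Starting from $d_n$, the first $k-1$ applications of
these functions stay inside the block, and
\[ N(d_n) \leq g^{2k}(d_n) \leq d_{n+1} < f_x(d_n). \]
As $N$ was arbitrary, $f_x \not\preceq \{f_{y_i} : i < \omega\}$.
\end{proof}

The Main Theorem is the case of constant sequences in the following result. Theories are regarded as
sets of sentences in a fixed countable language.

\begin{theorem} \label{t:main}
Let $T$ be low, and let $\leq$ be an $F_\sigma$ quasi-order on a compact metrizable space $X$. There is
a Borel map $\bar x \mapsto T_{\bar x}$ from $X^\omega$ to the low theories such that each $T_{\bar x}$
is strictly above $T$ in Keisler's order, and
\[ T_{\bar x} \tlf T_{\bar y} \iff (\forall i)(\exists j)(x_i \leq y_j). \]
\end{theorem}

\begin{proof}
Let $\{g_0\}$ control $T$, and put $g(d) = g_0^{d+1}(d)$. Then $g \geq g_0$ is a growth function and
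$g \not\preceq \{g_0\}$. Apply Lemma \ref{l:code} to $g$, and let
\[ T_{\bar x} = T \oplus \bigoplus_{i<\omega} S_{f_{x_i}}. \]
This theory is low, by Claim \ref{c:Sf} and Observation \ref{o:sum}, and $T \tlf T_{\bar x}$. Since
$f_{x_0} \geq g$, Theorem \ref{t:low} gives $S_{f_{x_0}} \not\tlf T$, and so $T_{\bar x} \not\tlf T$.
Every set $\{f_{y_j} : j < \omega\}$ controls $T$. The displayed equivalence therefore follows from
Theorem \ref{t:compare} and Lemma \ref{l:code}.

To fix the language, identify each $V_d$ with a subset of $\omega$ and declare the unused predicates
empty. The axioms of $T_{\bar x}$ depend in a Borel way on $\bar x$, and hence so do their consequences.
\end{proof}

\begin{cor}
Let $T$ be low.
\begin{enumerate}
\item The low theories strictly above $T$ contain a copy of $\mcp(\omega)/I$ for every $F_\sigma$ ideal
$I$. They also contain a copy of every partial order of size at most $2^{\aleph_0}$ in which each element
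has countably many predecessors. In particular they contain infinite descending chains and antichains of
size $2^{\aleph_0}$.
\item If $T \tlf T'$ and $T'$ is not low, these copies lie strictly below $T'$.
\item There is no maximal low theory. Every cofinal family of low theories has size at least the
dominating number $\mathfrak{d}$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The relation $a \setminus b \in I$ is an $F_\sigma$ quasi-order on $\mcp(\omega)$. For the second
statement, take equality on $X = 2^\omega$. Identify the partial order with a subset of $X$, and send
each element to an enumeration of the elements below or equal to it.

(2) By Theorem \ref{t:low} and Observation \ref{o:sum}, $T_{\bar x} \tlf T'$. Some $S_f$ is below $T'$
and not below the low theory $T_{\bar x}$, so the inequality is strict.

(3) The first statement follows from (1). Given a cofinal family, choose a controlling function for each
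member. Every $S_f$ lies below some member, so by Theorem \ref{t:low} the iterates of the chosen
functions form a dominating family.
\end{proof}

\section{The order on the hypergraphs} \label{s:hyper}

This section is independent of \S\S\ref{s:cover}--\ref{s:main}. Again we translate saturation into a
property of internal sets, and the property turns out not to mention $n$.

\begin{defn}
For $k \geq 2$, we say $\de$ has $\Face(k)$ when the following holds. Let $K$ be hyperfinite, let
$A \subseteq K$ be small, and let $W \subseteq [K]^{k+1}$ be internal, with no member contained in $A$.
Then there is an internal $W' \subseteq [K]^k$, with no member contained in $A$, such that each member
of $W$ contains a member of $W'$.
\end{defn}

\begin{claim} \label{c:up}
$\Face(k)$ implies $\Face(k+1)$.
\end{claim}

\begin{proof}
Let $A \subseteq K$ and $W \subseteq [K]^{k+2}$ be given. On the set $K \times K$ consider
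\[ W_1 = \{ \{a\} \times v : v \in [K]^{k+1},\ v \cup \{a\} \in W \}. \]
No member of $W_1$ is contained in $A \times A$. Let $W'_1 \subseteq [K \times K]^k$ be given by
$\Face(k)$, and put
\[ W' = \{ u \cup \{a\} : u \in [K]^k,\ a \in K \setminus u,\ \{a\} \times u \in W'_1 \}. \]
No member of $W'$ is contained in $A$. Given $w \in W$, choose any $a \in w$. The set
$\{a\} \times (w \setminus \{a\})$ belongs to $W_1$, so it contains some $\{a\} \times u \in W'_1$. Then
$u \cup \{a\} \subseteq w$ belongs to $W'$.
\end{proof}

\begin{lemma} \label{l:face}
For $n > k \geq 2$, $\de$ is good for $T_{n,k}$ if and only if it has $\Sep$ and $\Face(k)$.
\end{lemma}

\begin{proof}
Fix $M \models T_{n,k}$. Suppose first that $\de$ is good for $T_{n,k}$. Then $\Sep$ holds by Theorem
\ref{t:A}. Let $K$, $A$, $W$ be as in the definition of $\Face(k)$. We use a partite construction, in the
spirit of \cite[\S 7]{U-card}. For $v \subseteq K$ put
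\[ v^* = (v \times \{0,\dots,k\}) \cup \{c_j : k < j < n\}, \]
where the $c_j$ are new points. Give $(a,i)$ the color $i$ and $c_j$ the color $j$, so there are $n$
colors. Declare a $(k+1)$-subset of $K^*$ to be an edge if its points have distinct colors, and either it
contains some $c_j$, or it is $\{(a_0,0),\dots,(a_k,k)\}$ with $\{a_0,\dots,a_k\} \in W$.

A clique with at least $k+1$ points has no repeated color. So there is no clique of size $n+1$, and we
may embed $K^*$ internally in $M^\lambda/\de$. A clique of size $n$ uses every color, and so yields a
member of $W$. Hence $A^*$ contains no clique of size $n$. It follows that
$\{R(x,u) : u \in [A^*]^k\}$ is consistent. Let $b$ realize it, and put
\[ W' = \{ v \in [K]^k : \neg R(b,u) \text{ for some } u \in [v^*]^k \}. \]
No member of $W'$ is contained in $A$. If $w = \{a_0,\dots,a_k\} \in W$, then
$\{(a_i,i) : i \leq k\} \cup \{c_j : k < j < n\}$ is a clique of size $n$. So $\neg R(b,u)$ holds for one
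of its $k$-subsets $u$. This $u$ is contained in $v^*$ for some $v \in [w]^k$, and then $v \in W'$.

Conversely, assume $\Sep$ and $\Face(k)$. Let $p(x)$ be a nonalgebraic complete type over a small
$A \subseteq M^\lambda/\de$, and let $K \supseteq A$ be hyperfinite. By $\Sep$ there is an internal
$Y \subseteq [K]^k$ such that
\[ Y \cap [A]^k = \{v \in [A]^k : R(x,v) \in p\}. \]
Let $W$ be the set of $R$-cliques $w \in [K]^n$ with $[w]^k \subseteq Y$. As $p$ is consistent, no member
of $W$ is contained in $A$. By Claim \ref{c:up} we may apply $\Face(n-1), \dots, \Face(k)$ in turn. This
gives an internal $W' \subseteq [K]^k$, with no member contained in $A$, such that each member of $W$
contains a member of $W'$.

Now no $R$-clique of size $n$ in $K$ has all its $k$-subsets in $Y \setminus W'$. Applying the extension
axioms of $T_{n,k}$ at each index, we find $b \notin K$ such that, for $v \in [K]^k$, $R(b,v)$ holds
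exactly when $v \in Y \setminus W'$. Since $Y \setminus W'$ and $Y$ agree on $[A]^k$, this $b$ realizes
$p$.
\end{proof}

For strictness we quote the following, translated into our indexing. The case $k' \geq k+2$ is due to
Malliaris and Shelah \cite{infinite}.

\begin{thm-lit}[Ulrich \cite{U-amalg}] \label{t:ulrich}
If $2 \leq k < k'$, then $T_{k+1,k} \not\tlf T_{k'+1,k'}$.
\end{thm-lit}

\begin{theorem} \label{t:hyper}
Let $n > k \geq 2$ and $n' > k' \geq 2$. Then $T_{n,k} \tlf T_{n',k'}$ if and only if $k \geq k'$. Thus the
classes of the generic clique-free hypergraphs are exactly those of the strictly descending chain
\[ \cdots \triangleleft T_{5,4} \triangleleft T_{4,3} \triangleleft T_{3,2}. \]
\end{theorem}

\begin{proof}
If $k \geq k'$, apply Lemma \ref{l:face} and Claim \ref{c:up}. In particular $T_{n,k}$ is equivalent to
$T_{k+1,k}$, and $T_{n',k'}$ to $T_{k'+1,k'}$. If $k < k'$, Theorem \ref{t:ulrich} therefore gives
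$T_{n,k} \not\tlf T_{n',k'}$.
\end{proof}

\end{document}
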